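\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\Grig}{\mathfrak G}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rank}}

\title{Recurrence of harmonic cocycles\\
and subgroups of simple groups of intermediate growth}
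\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the representation spanned by a harmonic cocycle of a
finitely generated Liouville group is recurrent: the identity is a strong
limit of finite-rank positive contractions whose commutators with the group
tend to zero in Hilbert--Schmidt norm. It follows that every finitely
generated simple group of subexponential growth has a faithful recurrent
representation.

Using this restriction, we construct a finitely generated $2$-group of
intermediate growth such that every finitely generated simple group
containing it has exponential growth. This gives a negative answer to
Nekrashevych's question whether every group of locally subexponential growth
embeds in a simple group of intermediate growth.

The same estimates show that an infinite finitely generated group of exponent
$N$ has growth at least $\exp(n^{1/(200N)})$.
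\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $K$ be a finitely generated group. Call a probability measure $\mu$ on
$K$ \emph{admissible} if it is symmetric and its support is a finite
generating set. The pair $(K,\mu)$ is \emph{Liouville} if all bounded
$\mu$-harmonic functions are constant. We call $K$ Liouville if this holds
for at least one admissible measure. Every group of subexponential growth
is Liouville.

Let $\pi$ be a unitary representation of $K$ on $\Hc$. A \emph{cocycle} is a
map $b:K\to\Hc$ with $b(gh)=b(g)+\pi(g)b(h)$. It is \emph{$\mu$-harmonic} if
$\sum_s\mu(s)b(s)=0$. The closed linear span of $b(K)$ is invariant, and we
say that $b$ \emph{spans} $\pi$ if this subspace is $\Hc$.

Call a unitary representation $\pi$ of a group $\Lambda$ \emph{recurrent} if
there are finite-rank operators $0\leq A_n\leq1$ such that
\[
 A_n\longrightarrow1\ \text{ strongly},\qquad
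 \|[A_n,\pi(g)]\|_2\longrightarrow0\quad(g\in\Lambda).
\]
Here $\|\cdot\|_2$ is the \emph{unnormalized} Hilbert--Schmidt norm. The
condition is due to Voiculescu \cite{Voi79}: it is the vanishing of his
quasicentral modulus for the Hilbert--Schmidt ideal. For the permutation
representation of a finitely generated group on an orbit, it is equivalent to
recurrence of the orbital graph; see Lemma~\ref{lem:orbital}.

\subsection*{Main results}

\paragraph{Recurrence of harmonic cocycles.}
The simple groups of intermediate growth of Nekrashevych \cite{Nek18} act
faithfully with orbital graphs quasi-isometric to lines or rays. Our first
theorem shows that a unitary form of this feature is forced by the growth
condition, however the group was constructed.

\begin{mainthm}[Harmonic cocycles of Liouville groups are recurrent]
\label{thm:recurrence}
Let $\mu$ be an admissible measure on $K$, and suppose that $(K,\mu)$ is
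Liouville.
\begin{enumerate}[label=(\roman*)]
\item Every representation spanned by a $\mu$-harmonic cocycle is recurrent.
\item If $K$ is infinite, it has a recurrent representation with infinite
image.
\end{enumerate}
In particular, every finitely generated simple or just-infinite Liouville
group has a faithful recurrent representation.
\end{mainthm}

The proof is in Section~\ref{sec:green}. We form the Green operator of the
covariance of the cocycle. The entropy inequality of Benjamini,
Duminil-Copin, Kozma and Yadin \cite{BDKY15} shows that the values of the
cocycle lie close to the part of $\Hc$ on which this operator is large.
Spectral cutoffs of the Green operator are then the required $A_n$.

The closest earlier argument is Ozawa's proof of Gromov's theorem
\cite{Oza18}; see also \cite{EO18}. The use of the covariance operator, and
its combination with the entropy inequality, come from that work. Ozawa
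obtains finite-dimensional subrepresentations when the entropy increments are
$O(1/n)$. Theorem~\ref{thm:recurrence} requires only that they tend to zero.
Its model case is the observation of Kaimanovich and Vershik \cite{KV83} that
a lamplighter group over a transient base is not Liouville.

\paragraph{A group with no simple overgroup of intermediate growth.}
Bartholdi and Erschler \cite{BE14} proved that every countable group of
locally subexponential growth embeds in a finitely generated group of
subexponential growth. Matte Bon \cite{MB15} embedded the generalized
Grigorchuk groups in finitely generated simple Liouville groups. Nekrashevych
\cite{NekSub} then embedded the first Grigorchuk group in a simple torsion
group of intermediate growth. In the introduction to that paper he asks
whether every group covered by the Bartholdi--Erschler theorem embeds in a
simple group of intermediate growth. We show that the answer is no.

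Let $\Grig$ be the first Grigorchuk group, and let $X$ be the orbit of
$1^\infty$ in the boundary of the binary tree. Take one dihedral group of
order $8$ for each point of $X$, and let $E(X)$ be their central product. Its
center is generated by an involution $z$. The group $\Grig$ acts on $E(X)$ by
permuting the factors, and we put
\[
 G=E(X)\rtimes\Grig .
\]

\begin{mainthm}[Failure of the simple embedding theorem]
\label{thm:nonembedding}
The group $G$ is a finitely generated $2$-group of intermediate growth. For
every homomorphism $\varphi$ from $G$ to an infinite finitely generated
Liouville group $K$, the normal closure of $\varphi(z)$ has infinite index
in $K$.

Consequently, every finitely generated simple or just-infinite group
containing $G$ has exponential growth, and has nonconstant bounded harmonic
functions for every admissible measure.
\end{mainthm}

The proof is in Section~\ref{sec:central}. Recurrence passes to subgroups, so
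by Theorem~\ref{thm:recurrence} it is enough to show that $z$ acts trivially
in every recurrent representation of $G$. Where $z$ acts as $-1$, the first
$k$ factors of $E(X)$ generate a matrix algebra of size $2^k$, although their
generators have length $O(k)$. Proposition~\ref{pro:sobolev} turns this into
a bound for the norm of an operator in terms of its Hilbert--Schmidt
commutators. Slofstra \cite{Slo18} used the same kind of anticommutation
relations to bound the dimension of approximate representations from below.

We know of no earlier example of a group of subexponential growth that is
excluded from all simple groups of intermediate growth.

\paragraph{Growth of groups of finite exponent.}
It is open whether a group of intermediate growth can satisfy a law
\cite{EZ26}, and in particular whether it can have finite exponent.
Grigorchuk's gap conjecture \cite{Gri91} predicts at least a stretched
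exponential lower bound. The results on this conjecture for residually finite
groups, for which see \cite{EMST26}, do not help here: by Zelmanov's theorem,
a finitely generated residually finite group of finite exponent is finite.
The best published lower bound that we know for this class is the general
bound $n^{(\log\log n)^c}$ of Shalom and Tao \cite{ST10}.

\begin{mainthm}[A stretched exponential gap in finite exponent]
\label{thm:exponent}
Let $K$ be an infinite group satisfying the law $g^N=1$, with a finite
symmetric generating set $S$. For all sufficiently large $n$, the ball of
radius $n$ satisfies
\[
 |B_{K,S}(n)|\geq\exp\bigl(n^{1/(200N)}\bigr).
\]
\end{mainthm}

The proof is in Section~\ref{sec:exponent}. If the growth is slower, the
operators $A_n$ can be chosen to be projections whose commutators are smaller
than a large negative power of their rank. They give approximate
representations whose traces are close to cyclotomic integers. A determinant
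estimate converts these into exact representations.

\subsection*{Comparison of the hypotheses}

The starting point of this paper is Zhang's study \cite{Zha26} of the growth
of simple groups arising from fragmentations of dihedral actions. Zhang shows
that the alternating full group can have exponential growth even when the
fragmentation is the Grigorchuk group. There the cause is positive entropy of
the Cantor action, and a different action gives intermediate growth
\cite{NekSub}. In Theorem~\ref{thm:nonembedding} the cause lies in the
abstract group $G$, so no choice of action or of simple overgroup avoids it.

Zhang's groups act faithfully with orbital graphs of linear growth, and
therefore have faithful recurrent representations. Thus the necessary
condition in Theorem~\ref{thm:recurrence} does not imply subexponential
growth, even for simple amenable torsion groups.

\begin{rem}[What remains open]\label{rem:open}
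Every finitely generated residually finite amenable group embeds in a finitely
generated simple amenable group \cite{KS23}. We do not know whether $G$ does.
By Corollary~\ref{cor:orbital}, such an overgroup could not act nontrivially
with recurrent orbital graphs. We also do not prove that infinite finitely
generated groups of finite exponent have exponential growth, and the exponent
in Theorem~\ref{thm:exponent} depends on $N$.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:preliminaries} collects the facts about entropy and
Dirichlet forms that we need. Section~\ref{sec:green} introduces the Green
operator and proves Theorem~\ref{thm:recurrence}. Section~\ref{sec:central}
treats central products and proves Theorem~\ref{thm:nonembedding}.
Section~\ref{sec:exponent} proves Theorem~\ref{thm:exponent} and is
independent of Section~\ref{sec:central}.

\section{Preliminaries}\label{sec:preliminaries}

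\paragraph{Notation.}
Hilbert spaces are complex and separable, and inner products are linear in
the first variable. We write $\|\cdot\|$ for the operator norm, so that
$\|A\|\leq\|A\|_2$. The letter $K$ denotes a group with an admissible measure
$\mu$. We put
\[
 S=\operatorname{supp}\mu,\qquad \kappa=\min_{s\in S}\mu(s),
\]
and write $Z_n=s_1\cdots s_n$ for the random walk with independent increments
of law $\mu$.

\subsection*{Entropy and harmonic functions}

A function $u:K\to\C$ is \emph{harmonic} if $u(g)=\sum_s\mu(s)u(gs)$ for all
$g$. Let $H_n$ be the Shannon entropy of $\mu^{*n}$, with natural logarithms,
and put $I_n=H_{n+1}-H_n$. Write $D(p\,\|\,q)=\sum p\log(p/q)$ for relative
entropy. Since $\mu^{*(n+1)}=\sum_s\mu(s)\,s\mu^{*n}$, and each translate
$s\mu^{*n}$ has entropy $H_n$, we have
\begin{equation}\label{eq:increment}
 I_n=\sum_{s\in S}\mu(s)D_{n,s},\qquad
 D_{n,s}=D\bigl(s\mu^{*n}\,\|\,\mu^{*(n+1)}\bigr).
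\end{equation}

\begin{thm}[Entropy criterion and existence of harmonic cocycles]
\label{thm:known}
Let $\mu$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite{Der80,KV83}} The sequence $I_n$ is nonincreasing. It
tends to zero if and only if $(K,\mu)$ is Liouville, and in that case $K$ is
amenable.
\item \textup{\cite{Mok95,KoS97}} If $K$ does not have property~$(T)$, in
particular if it is infinite and amenable, then some unitary representation
of $K$ has a nonzero $\mu$-harmonic cocycle.
\end{enumerate}
\end{thm}

A short proof of (ii) is given in \cite{Oza18}. By (i),
\begin{equation}\label{eq:volume}
 nI_n\leq H_n\leq\log|B_{K,S}(n)|.
\end{equation}
Hence subexponential growth implies the Liouville property for every
admissible measure.

The next lemma is the inequality of \cite{BDKY15} in the form we use.

\begin{lem}[Entropy inequality]\label{lem:entropy}
For every harmonic function $u$, every $s\in S$ and every $n\geq1$,
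\[
 |u(s)-u(e)|^2\leq\frac4\kappa\,D_{n,s}\,\Ex|u(Z_{n+1})|^2 .
\]
\end{lem}
\begin{proof}
Put $p=s\mu^{*n}$ and $q=\mu^{*(n+1)}$. By harmonicity, $\sum pu=u(s)$ and
$\sum qu=u(e)$. The inequality $-\log x\geq1-x$ gives
\[
 D(p\,\|\,q)=-2\sum p\log\sqrt{q/p}\geq2-2\sum\sqrt{pq}
 =\sum(\sqrt p-\sqrt q)^2.
\]
By the Cauchy--Schwarz inequality,
\[
 \Bigl|\sum(p-q)u\Bigr|^2
 \leq\sum(\sqrt p-\sqrt q)^2\cdot\sum(\sqrt p+\sqrt q)^2|u|^2 .
\]
Finally $p\leq q/\kappa$, so $(\sqrt p+\sqrt q)^2\leq4q/\kappa$.
\end{proof}

\subsection*{The Dirichlet form on Hilbert--Schmidt operators}

For a unitary representation $\pi$ of $K$, put
\[
 \Phi(A)=\sum_s\mu(s)\,\pi(s)A\pi(s)^{-1}.
\]
This map preserves positivity and traces. For self-adjoint Hilbert--Schmidt
operators $A,B$, define
\begin{equation}\label{eq:dirichlet}
 \En(A,B)=\frac12\sum_s\mu(s)\Tr\bigl([A,\pi(s)]^*[B,\pi(s)]\bigr)
         =\Tr\bigl(A(B-\Phi(B))\bigr).
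\end{equation}
The second equality follows by expanding and using the symmetry of $\mu$.
Write $\En(A)=\En(A,A)$. The function $g\mapsto\|[A,\pi(g)]\|_2$ is symmetric
and subadditive, so
\begin{equation}\label{eq:commutator}
 \|[A,\pi(g)]\|_2\leq|g|_S\sqrt{2\En(A)/\kappa}.
\end{equation}

\begin{lem}[Energy of a spectral cutoff]\label{lem:markov}
Let $\Gamma$ be a positive trace-class operator. Let
$f:[0,\infty)\to[0,\infty)$ be nondecreasing and $L$-Lipschitz, with
$f(0)=0$. Then
\[
 \En(f(\Gamma))\leq L\,\En(f(\Gamma),\Gamma).
\]
\end{lem}
\begin{proof}
Choose an orthonormal basis $(e_i)$ with $\Gamma e_i=\gamma_ie_i$, and put
$c_{ij}=\frac12\sum_s\mu(s)|\langle\pi(s)e_j,e_i\rangle|^2$. Computing the
commutators in this basis gives
\[
 \begin{aligned}
 \En(f(\Gamma))&=\sum_{i,j}c_{ij}\bigl(f(\gamma_i)-f(\gamma_j)\bigr)^2,\\
 \En(f(\Gamma),\Gamma)&=\sum_{i,j}c_{ij}
   \bigl(f(\gamma_i)-f(\gamma_j)\bigr)(\gamma_i-\gamma_j).
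 \end{aligned}
\]
The inequality holds term by term.
\end{proof}

\subsection*{Recurrent representations}

Finite-dimensional representations are recurrent: take $A_n=1$. If $\pi$ is a
recurrent representation of $\Lambda$ and $\varphi:\Lambda'\to\Lambda$ is a
homomorphism, then $\pi\circ\varphi$ is recurrent, with the same operators
$A_n$.

\begin{lem}[Permutation representations]\label{lem:orbital}
Let a finitely generated group act transitively on a set $Y$. The
representation on $\ell^2(Y)$ is recurrent if and only if the orbital graph is
recurrent.
\end{lem}
\begin{proof}
By the Dirichlet criterion \cite[Section~2]{Woe00}, the graph is recurrent if
and only if there are finitely supported functions $a_n:Y\to[0,1]$ that tend
to $1$ pointwise and satisfy $\sum_y|a_n(sy)-a_n(y)|^2\to0$ for each generator
$s$. Given such functions, let $A_n$ be multiplication by $a_n$.

Conversely, given $A_n$, put $a_n(y)=\langle A_n\delta_y,\delta_y\rangle$.
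These functions tend to $1$ pointwise, and the sum above is at most
$\|[A_n,\pi(s)]\|_2^2$. They belong to $\ell^2(Y)$, so we can truncate them to
finite sets with arbitrarily small $\ell^2$-error.
\end{proof}

\section{Green operators and recurrence of harmonic cocycles}
\label{sec:green}

\subsection{The Green operator and its spectral cutoffs}

\begin{convention}\label{conv:cocycle}
In this subsection $b$ is a nonzero $\mu$-harmonic cocycle spanning
$(\pi,\Hc)$, normalized by $\sum_s\mu(s)\|b(s)\|^2=1$. We do not assume that
$(K,\mu)$ is Liouville.
\end{convention}

\begin{Def}[Covariance and Green operators]
The \emph{covariance operator} of $b$ is
\[
 Qv=\sum_s\mu(s)\langle v,b(s)\rangle\,b(s).
\]
It is positive and has trace one. For $n\geq1$, the \emph{Green operator at
time $n$} is
\[
 \Gamma_n=\sum_{i\geq0}\Bigl(\frac n{n+1}\Bigr)^i\Phi^i(Q).
\]
The series converges in trace norm. Thus $\Gamma_n\geq0$ and
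$\Tr\Gamma_n=n+1$.
\end{Def}

\begin{pro}[Two estimates for the Green operator]\label{pro:green}
Let $n\geq1$.
\begin{enumerate}[label=(\roman*)]
\item If $A$ is Hilbert--Schmidt and $0\leq A\leq1$, then
$\En(A,\Gamma_n)\leq1$.
\item For every $t>0$,
\[
 \sum_s\mu(s)\bigl\langle(\Gamma_n+t)^{-1}b(s),b(s)\bigr\rangle
 \leq\frac{12}\kappa I_n .
\]
\end{enumerate}
\end{pro}
\begin{proof}
By definition $\Gamma_n=Q+\frac n{n+1}\Phi(\Gamma_n)$, so
$\Gamma_n-\Phi(\Gamma_n)\leq Q$. Formula~\eqref{eq:dirichlet} gives
$\En(A,\Gamma_n)\leq\Tr(AQ)\leq1$. This proves (i).

For (ii), fix $v\in\Hc$ and put $u(g)=\langle b(g),v\rangle$. This function is
harmonic and vanishes at $e$. The martingale $u(Z_i)$ has increments
$\langle\pi(Z_i)b(s_{i+1}),v\rangle$, whose second moments are
$\langle\Phi^i(Q)v,v\rangle$. Since $(n/(n+1))^i\geq1/3$ for $i\leq n$,
\[
 \Ex|u(Z_{n+1})|^2=\sum_{i=0}^n\langle\Phi^i(Q)v,v\rangle
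 \leq3\langle\Gamma_nv,v\rangle .
\]
Lemma~\ref{lem:entropy} therefore gives
\begin{equation}\label{eq:domination}
 |\langle b(s),v\rangle|^2\leq\frac{12}\kappa D_{n,s}
 \bigl\langle(\Gamma_n+t)v,v\bigr\rangle
 \qquad(s\in S,\ v\in\Hc).
\end{equation}
Take $v=(\Gamma_n+t)^{-1}b(s)$. Both inner products in
\eqref{eq:domination} then equal
$x_s=\langle(\Gamma_n+t)^{-1}b(s),b(s)\rangle\geq0$. Hence
$x_s\leq12D_{n,s}/\kappa$. Average over $s$ and use \eqref{eq:increment}.
\end{proof}

\begin{pro}[Finite-rank cutoffs]\label{pro:cutoff}
Let $t>0$. Let $f:[0,\infty)\to[0,1]$ be nondecreasing and $L$-Lipschitz,
equal to $0$ on $[0,t]$ and to $1$ on $[2t,\infty)$. Then $A=f(\Gamma_n)$
satisfies $0\leq A\leq1$ and
\[
 \rk A\leq\frac{n+1}t,\qquad \En(A)\leq L,\qquad
 \sum_s\mu(s)\|(1-A)b(s)\|^2\leq\frac{36}\kappa\,tI_n .
\]
\end{pro}
\begin{proof}
The operator $\Gamma_n$ has at most $(n+1)/t$ eigenvalues above $t$, counted
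with multiplicity. This gives the rank bound. The energy bound follows from
Lemma~\ref{lem:markov} and Proposition~\ref{pro:green}(i). For the last bound,
note that $(1-f(x))^2\leq3t/(x+t)$ for all $x\geq0$, and apply
Proposition~\ref{pro:green}(ii).
\end{proof}

\begin{lem}[Convergence on the whole space]\label{lem:strong}
Let $0\leq A_n\leq1$ be finite-rank operators. If $\En(A_n)\to0$ and
$A_nb(s)\to b(s)$ for every $s\in S$, then $A_n\to1$ strongly.
\end{lem}
\begin{proof}
By \eqref{eq:commutator}, $\|[A_n,\pi(g)]\|\to0$ for every $g$. Hence
$A_n\pi(g)b(s)\to\pi(g)b(s)$. Every value of $b$ is a finite sum of vectors
$\pi(g)b(s)$, so these vectors span a dense subspace. Since $\|A_n\|\leq1$,
the convergence extends to $\Hc$.
\end{proof}

\begin{lem}[Finite linear part]\label{lem:finite-image}
If $\pi(K)$ is finite, then a finite-index subgroup of $K$ maps onto $\Z$.
\end{lem}
\begin{proof}
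On $K_0=\ker\pi$, the cocycle is a homomorphism to the additive group of
$\Hc$. If it vanished there, it would be constant on each coset $gK_0$, and
hence bounded. This is impossible, because orthogonality of the martingale
increments gives $\Ex\|b(Z_n)\|^2=n$. Thus $b(K_0)$ is a nontrivial finitely
generated torsion-free abelian group.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:recurrence}}

\begin{proof}
For (i), we may assume Convention~\ref{conv:cocycle}. By
Theorem~\ref{thm:known}(i), $I_n\to0$. Choose $t_n\to\infty$ with
$t_nI_n\to0$. Let $f_n$ be $0$ on $[0,t_n]$, $1$ on $[2t_n,\infty)$, and
linear in between, and put $A_n=f_n(\Gamma_n)$.
Proposition~\ref{pro:cutoff} shows that $A_n$ has finite rank, that
$\En(A_n)\leq1/t_n$, and that $A_nb(s)\to b(s)$ for $s\in S$. By
\eqref{eq:commutator} and Lemma~\ref{lem:strong}, $\pi$ is recurrent.

For (ii), the group $K$ is infinite and amenable. By
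Theorem~\ref{thm:known}(ii), it has a nonzero harmonic cocycle. The
representation $\pi$ spanned by this cocycle is recurrent by (i). If $\pi(K)$
is infinite, we are done. Otherwise Lemma~\ref{lem:finite-image} gives a
finite-index subgroup with a unitary character of infinite image. The induced
representation of $K$ has infinite image. It is finite-dimensional, and
therefore recurrent.

If $K$ is just-infinite, which includes the infinite simple case, every
representation with infinite image is faithful. If $K$ is finite, use the
regular representation.
\end{proof}

\section{Construction via central products}\label{sec:central}

\subsection{Central products over an infinite orbit}

Let $\Lambda$ be a group with a finite generating set $T$, acting transitively
on an infinite set $Y$. Fix $o\in Y$.

\begin{Def}[The central product]\label{def:central}
Let $E(Y)$ be the set of triples $(a,a',\varepsilon)$, where
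$a,a':Y\to\mathbb F_2$ are finitely supported and
$\varepsilon\in\mathbb F_2$, with the product
\[
 (a,a',\varepsilon)(c,c',\delta)
 =\Bigl(a+c,\ a'+c',\ \varepsilon+\delta+\sum_{y\in Y}a'(y)c(y)\Bigr).
\]
It is a group, generated by the involutions
\[
 p_y=(1_y,0,0),\qquad q_y=(0,1_y,0),\qquad z=(0,0,1).
\]
Any two of these commute, except that $q_yp_y=zp_yq_y$. The group $\Lambda$
acts on $E(Y)$ by permuting the coordinates, and we put
\[
 G(\Lambda,Y)=E(Y)\rtimes\Lambda .
\]
\end{Def}

The element $z$ is nontrivial and central in $G(\Lambda,Y)$. By transitivity,
the finite set $\Sigma=T\cup\{p_o,q_o\}$ generates this group. Each
$\langle p_y,q_y\rangle$ is a dihedral group $D_8$ of order $8$, and these
subgroups commute with each other. Thus $G(\Lambda,Y)$ is a quotient of the
permutational wreath product $D_8\wr_Y\Lambda$.

\begin{pro}[Commutators control the operator norm]\label{pro:sobolev}
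Let $\pi$ be a unitary representation of $G(\Lambda,Y)$ with $\pi(z)=-1$.
For every Hilbert--Schmidt operator $A$,
\[
 \|A\|\leq20\max_{s\in\Sigma}\|[A,\pi(s)]\|_2 .
\]
\end{pro}
\begin{proof}
Denote the maximum by $\delta$. List the points of $Y$ as $y_1=o,y_2,\ldots$
in order of their distance from $o$ in the orbital graph. Then $y_k$ is at
distance at most $k-1$ from $o$. Hence $p_k=p_{y_k}$ and $q_k=q_{y_k}$ have
word length at most $2k-1$.

We first show that a Hilbert--Schmidt operator $B$ commuting with $\pi(p_j)$
and $\pi(q_j)$ for all $j\leq k$ satisfies
\begin{equation}\label{eq:multiplicity}
 \|B\|\leq2^{-k/2}\|B\|_2 .
\end{equation}
Decompose $\Hc$ into the joint eigenspaces $\Hc_\epsilon$ of
$\pi(p_1),\ldots,\pi(p_k)$, indexed by $\epsilon\in\{\pm1\}^k$. Since
$\pi(z)=-1$, the unitary $\pi(q_j)$ changes the $j$th sign and preserves the
others. Thus $B$ preserves each $\Hc_\epsilon$, and its $2^k$ restrictions are
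unitarily equivalent. Each restriction has operator norm $\|B\|$ and
Hilbert--Schmidt norm $2^{-k/2}\|B\|_2$. This proves \eqref{eq:multiplicity}.

Now define
\[
 M_k(B)=\frac14\sum_{g\in\{1,\,p_k,\,q_k,\,p_kq_k\}}\pi(g)B\pi(g)^{-1}.
\]
The conjugation action of $E(Y)$ on operators factors through the abelian
group $E(Y)/\langle z\rangle$. The maps $M_k$ are therefore commuting
orthogonal projections on the space of Hilbert--Schmidt operators. The range
of $M_k$ consists of the operators commuting with $\pi(p_k)$ and $\pi(q_k)$.
The bound on word lengths gives
\[
 \|A-M_k(A)\|_2\leq\tfrac14(0+1+1+2)(2k-1)\delta=(2k-1)\delta .
\]

Put $B_0=A$ and $B_k=M_1\cdots M_k(A)$. The difference
\[
 B_{k-1}-B_k=M_1\cdots M_{k-1}\bigl(A-M_k(A)\bigr)
\]
has Hilbert--Schmidt norm at most $(2k-1)\delta$, and commutes with
$\pi(p_j)$ and $\pi(q_j)$ for $j<k$. By \eqref{eq:multiplicity},
\[
 \|B_{k-1}-B_k\|\leq2^{-(k-1)/2}(2k-1)\delta,\qquad
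 \|B_k\|\leq2^{-k/2}\|A\|_2\longrightarrow0 .
\]
Summing the telescoping series, with $r=2^{-1/2}$, we obtain
\[
 \|A\|\leq\delta\sum_{k\geq1}(2k-1)r^{k-1}
 =\frac{1+r}{(1-r)^2}\,\delta\leq20\delta. \qedhere
\]
\end{proof}

\begin{cor}[Recurrent representations kill the involution $z$]
\label{cor:kills}
Every recurrent representation $\pi$ of $G(\Lambda,Y)$ satisfies $\pi(z)=1$.
\end{cor}
\begin{proof}
The projection $P=(1-\pi(z))/2$ commutes with $\pi$, and $z$ acts as $-1$ on
its range. Let $(A_n)$ be as in the definition of recurrence. We have
$[PA_nP,\pi(s)]=P[A_n,\pi(s)]P$, so Proposition~\ref{pro:sobolev} gives
$\|PA_nP\|\to0$. On the other hand, $PA_nP\to P$ strongly. Hence $P=0$.
\end{proof}

\begin{thm}[Homomorphisms to Liouville groups]\label{thm:general}
Let a finitely generated group $\Lambda$ act transitively on an infinite set
$Y$. Let $K$ be an infinite finitely generated Liouville group, and let
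$\varphi:G(\Lambda,Y)\to K$ be a homomorphism. Then the normal closure of
$\varphi(z)$ has infinite index in $K$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:recurrence}(ii), $K$ has a recurrent representation $\pi$
whose kernel has infinite index. The representation $\pi\circ\varphi$ is
recurrent. By Corollary~\ref{cor:kills}, $\varphi(z)\in\ker\pi$.
\end{proof}

\subsection{The example of intermediate growth}

We use two published results. The first Grigorchuk group $\Grig$ is a
finitely generated $2$-group of intermediate growth \cite{Gri85}. For the
infinite orbit $X$ of $1^\infty$ and every nontrivial finite group $F$, the
group $F\wr_X\Grig$ has growth equivalent to $\exp(n^\alpha)$, where
$\alpha=0.7674\ldots$ \cite[Lemma~5.1]{BE12}.

\begin{proof}[Proof of Theorem~\ref{thm:nonembedding}]
The group $G=G(\Grig,X)$ is finitely generated. It is a $2$-group, since
$E(X)$ has exponent $4$ and $G/E(X)\cong\Grig$. The surjections
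\[
 D_8\wr_X\Grig\longrightarrow G\longrightarrow\Grig
\]
show that its growth is superpolynomial and at most $\exp(Cn^\alpha)$. The
assertion about homomorphisms is Theorem~\ref{thm:general}.

Let $K$ be a finitely generated simple or just-infinite group containing $G$.
Then $K$ is infinite. Since $z\neq1$, its normal closure has finite index in
$K$. Thus $(K,\mu)$ is not Liouville for any admissible $\mu$. By
Theorem~\ref{thm:known}(i) and \eqref{eq:volume}, $K$ has exponential growth.
\end{proof}

\begin{cor}[Actions with recurrent orbital graphs]\label{cor:orbital}
In every action of $G$ with recurrent orbital graphs, $z$ acts trivially. If
$K$ is a finitely generated simple group containing $G$, then every orbital
graph of $K$ with more than one vertex is transient.
\end{cor}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:orbital} and
Corollary~\ref{cor:kills}, applied to each orbit. For the second, a recurrent
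orbital graph of $K$ gives a recurrent representation of $K$. Its kernel
contains $z$, and is therefore all of $K$.
\end{proof}

In particular, $G$ is not a subgroup of any of the simple amenable torsion
groups constructed in \cite{Nek18,Zha26}.

\begin{rem}[A solvable example]
Let $\Z$ act on itself by translations. The group $G(\Z,\Z)$ is a central
extension of the lamplighter group $(\Z/2\Z)^2\wr\Z$ with kernel of order two.
The lamplighter group is Liouville \cite{KV83}, and passing to this quotient
changes $H_n$ by at most $\log2$. Thus $G(\Z,\Z)$ is a solvable Liouville
group. By Theorem~\ref{thm:general}, it embeds in no finitely generated simple
Liouville group.
\end{rem}

\section{Growth of groups of finite exponent}\label{sec:exponent}

We use Burnside's theorem that a subgroup of $\mathrm{GL}_r(\C)$ of finite
exponent is finite. We also use the solution of the restricted Burnside
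problem: the order of a finite $k$-generated group satisfying $g^N=1$ is
bounded in terms of $k$ and $N$. This is due to Zelmanov for prime powers. The
general case follows from the Hall--Higman reduction and the classification of
finite simple groups; see \cite{Zel91,VL93}.

\begin{convention}\label{conv:exponent}
Let $K$ be infinite and satisfy $g^N=1$, so that $N\geq2$. Let $\mu$ be
admissible, and put $c=1/(200N)$. Suppose, for a contradiction, that
\begin{equation}\label{eq:slow}
 I_n\leq n^{c-1}
\end{equation}
for infinitely many $n$. By Theorem~\ref{thm:known}, there is a harmonic
cocycle $b$ spanning a representation $\pi$ as in
Convention~\ref{conv:cocycle}. Below, $n$ satisfies \eqref{eq:slow} and is
sufficiently large.
\end{convention}

\subsection{Approximate representations and their rounded traces}

\begin{lem}[Almost invariant projections]\label{lem:projections}
There are orthogonal projections $P_n$, tending strongly to $1$, such that
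\[
 1\leq\rk P_n\leq2n^{2c},\qquad
 \|[P_n,\pi(s)]\|\leq\tfrac12n^{-2/5}\quad(s\in S).
\]
\end{lem}
\begin{proof}
Put $t=n^{1-2c}$. The operator $\Gamma_n$ has at most $2n^{2c}$ eigenvalues
above $t$. Hence $(t,2t)$ contains an open interval of length at least
$t/(3n^{2c})$ without eigenvalues. Let $f$ increase linearly from $0$ to $1$
across this interval and be constant on either side. Then $P_n=f(\Gamma_n)$ is
a projection. Proposition~\ref{pro:cutoff} gives $\En(P_n)\leq3n^{4c-1}$, and
\eqref{eq:commutator} gives the commutator bound. Since $tI_n\leq n^{-c}$, the
same proposition and Lemma~\ref{lem:strong} show that $P_n\to1$ strongly. In
particular, $P_n\neq0$ for large $n$.
\end{proof}

Fix $n$, and put $W=P_n\Hc$ and $d=\dim W$. For $s\in S$, let $U(s)$ be the
unitary part of the polar decomposition of $P_n\pi(s)|_W$. With
$\eta=\frac12n^{-2/5}$, we have $\|(1-P_n)\pi(s)P_n\|\leq\eta$, so the
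singular values of this compression lie in $[1-\eta,1]$. Thus
$\|\pi(s)\xi-U(s)\xi\|\leq2\eta\|\xi\|$ for $\xi\in W$. Extend $U$
multiplicatively to the free monoid $S^*$. Telescoping gives
\begin{equation}\label{eq:approx}
 \|\pi(w)\xi-U(w)\xi\|\leq|w|\,n^{-2/5}\|\xi\|
 \qquad(w\in S^*,\ \xi\in W).
\end{equation}

Call a word \emph{short} if its length is at most $n^{1/10}$. For a short word
$w$, apply \eqref{eq:approx} to $w^N$ to get $\|U(w)^N-1\|\leq Nn^{-3/10}$.
Every eigenvalue of $U(w)$ is therefore within $2n^{-3/10}$ of a unique $N$th
root of unity. Replacing each eigenvalue by that root gives a unitary $V(w)$
with
\begin{equation}\label{eq:rounding}
 V(w)^N=1,\qquad \|V(w)-U(w)\|\leq2n^{-3/10}.
\end{equation}
Put $\chi(w)=\Tr V(w)$. This is a sum of $d$ roots of unity of order dividing
$N$.

\begin{lem}[The rounded trace has small rank]\label{lem:rank}
Put $M=2d^2$.
\begin{enumerate}[label=(\roman*)]
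\item If two short words represent the same element of $K$, then $\chi$ takes
the same value on them.
\item Every matrix $(\chi(u_iv_j))_{i,j}$ in which all the words $u_iv_j$ are
short has rank less than $M$.
\end{enumerate}
\end{lem}
\begin{proof}
If $w=w'$ in $K$, then \eqref{eq:approx} and \eqref{eq:rounding} give
$\|V(w)-V(w')\|\leq6n^{-3/10}$. The spectral projection of $V(w)$ at a root of
unity $\zeta$ is $\frac1N\sum_{k=0}^{N-1}\zeta^{-k}V(w)^k$. Corresponding
spectral projections of $V(w)$ and $V(w')$ thus differ in norm by less than
$1$, and so have equal rank. This proves (i).

For (ii), let $\Delta$ be the determinant of an $M\times M$ matrix of the given
form. The entries have modulus at most $d$, so all singular values are at most
$Md$. The matrix $(\Tr U(u_i)U(v_j))_{i,j}$ has rank at most $d^2$, and its
entries differ from the given ones by at most $2dn^{-3/10}$. Hence at least
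$M-d^2=d^2$ singular values are at most $2Mdn^{-3/10}$. It follows that
\[
 |\Delta|\leq(Md)^M\bigl(2n^{-3/10}\bigr)^{d^2}.
\]
The number $\Delta$ is an algebraic integer in the $N$th cyclotomic field,
which has degree at most $N$. Each Galois conjugate of the matrix again has
entries of modulus at most $d$, so its determinant has modulus at most
$(Md)^M$. The field norm of $\Delta$ is therefore an integer of absolute value
at most
\[
 \bigl(2n^{-3/10}(Md)^{2N}\bigr)^{d^2}.
\]
Since $Md\leq16n^{6c}$, we have $(Md)^{2N}\leq16^{2N}n^{3/50}$. The bound is
less than $1$ for large $n$, so $\Delta=0$.
\end{proof}

\subsection{Passage to an exact representation}

The next argument is a truncated form of the standard construction of a
representation from a Hankel matrix of finite rank \cite{Fli74}.

\begin{pro}[An exact finite model]\label{pro:exact}
Put $m=\lfloor n^{1/15}\rfloor$. There is a homomorphism $\sigma$ from $S^*$
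onto a finite group satisfying $g^N=1$, such that
\[
 |w|\leq m\ \text{ and }\ \sigma(w)=1\quad\Longrightarrow\quad V(w)=1 .
\]
\end{pro}
\begin{proof}
Since $M\leq8n^{4c}$, for large $n$ we have
\begin{equation}\label{eq:scales}
 2Mm\leq n^{1/10},\qquad NM^{2N}\leq m .
\end{equation}
For $j\leq Mm$, put $\mathsf H_j=(\chi(uv))_{|u|,|v|\leq j}$. The ranks of
these matrices are nondecreasing in $j$, and are less than $M$ by
Lemma~\ref{lem:rank}(ii). Hence there is $j\leq(M-1)m$ for which $\mathsf H_j$
and $\mathsf H_{j+m}$ have the same rank $r$. Choose row vectors $\ell_u$ and
column vectors $x_v$ of length $r$ with
\[
 \chi(uv)=\ell_ux_v\qquad(|u|,|v|\leq j+m).
\]
Because $\mathsf H_j$ already has rank $r$, the vectors $\ell_u$ with
$|u|\leq j$ span all rows, and the vectors $x_v$ with $|v|\leq j$ span all
columns.

For $s\in S$, define a linear map of $\C^r$ by
\[
 \sigma(s)x_v=x_{sv}\qquad(|v|<j+m).
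\]
To see that it is well defined, suppose that $\sum_va_vx_v=0$. For
$|u|\leq j$,
\[
 \ell_u\sum_va_vx_{sv}=\sum_va_v\chi(usv)=\ell_{us}\sum_va_vx_v=0,
\]
so $\sum_va_vx_{sv}=0$. Extend $\sigma$ multiplicatively to $S^*$. Then
\begin{equation}\label{eq:realization}
 \ell_u\sigma(w)x_v=\chi(uwv)\qquad(|u|,|v|\leq j,\ |w|\leq m).
\end{equation}
By Lemma~\ref{lem:rank}(i), $\sigma(w)=1$ whenever $|w|\leq m$ and $w=1$ in
$K$. In particular, \eqref{eq:scales} gives $\sigma(w)^N=1$ for
$|w|\leq M^{2N}$.

We extend this identity to all words. Let $L_k$ be the span of the elements
$\sigma(w)^{\otimes N}\oplus1$ with $|w|\leq k$. These spaces increase with
$k$, and they stay constant once two consecutive ones agree. They lie in a
space of dimension $r^{2N}+1\leq M^{2N}$, so they are all contained in
$L_{M^{2N}}$. The linear map
\[
 (A_1\otimes\cdots\otimes A_N)\oplus a\longmapsto A_1\cdots A_N-a\cdot1
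\]
vanishes on $L_{M^{2N}}$. Thus $\sigma(w)^N=1$ for every $w\in S^*$. The image
of $\sigma$ is therefore a group, and it is finite by Burnside's theorem.

Finally, suppose that $|w|\leq m$ and $\sigma(w)=1$. Taking $u$ and $v$ empty
in \eqref{eq:realization} gives $\chi(w)=\chi(\varnothing)=d$. A unitary of
$W$ with trace $d$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Let $\mu$ be uniform on $S$, and assume Convention~\ref{conv:exponent}. By the
solution of the restricted Burnside problem, the finite groups in
Proposition~\ref{pro:exact} have order bounded independently of $n$. Up to
isomorphism, there are only finitely many homomorphisms from $S^*$ onto groups
of bounded order. After passing to a subsequence, we may therefore assume that
$\sigma:S^*\to F$ does not depend on $n$.

Fix a word $w$ with $\sigma(w)=1$. For large $n$ we have $V(w)=1$, so
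\eqref{eq:approx} and \eqref{eq:rounding} give $\|(\pi(w)-1)P_n\|\to0$. Since
$P_n\to1$ strongly, $\pi(w)=1$.

If now $\sigma(w)=\sigma(w')$, then $\sigma(w^{N-1}w')=1$. Hence
$\pi(w)^{N-1}\pi(w')=1$, that is, $\pi(w)=\pi(w')$. Thus $\pi(K)$ is finite. By
Lemma~\ref{lem:finite-image}, a subgroup of $K$ maps onto $\Z$. This is
impossible in a torsion group.

We conclude that $I_n>n^{c-1}$ for all sufficiently large $n$. By
\eqref{eq:volume}, $\log|B_{K,S}(n)|\geq n^c$ for these $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE12}
L.~Bartholdi and A.~Erschler,
\emph{Growth of permutational extensions},
Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BE14}
L.~Bartholdi and A.~Erschler,
\emph{Imbeddings into groups of intermediate growth},
Groups Geom. Dyn. \textbf{8} (2014), 605--620.

\bibitem{BDKY15}
I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin,
\emph{Disorder, entropy and harmonic functions},
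Ann. Probab. \textbf{43} (2015), 2332--2373.

\bibitem{Der80}
Y.~Derriennic,
\emph{Quelques applications du th\'eor\`eme ergodique sous-additif},
Ast\'erisque \textbf{74} (1980), 183--201.

\bibitem{EMST26}
S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey,
\emph{Diameter bounds for arbitrary finite groups and applications},
arXiv:2604.15303.

\bibitem{EO18}
A.~Erschler and N.~Ozawa,
\emph{Finite-dimensional representations constructed from random walks},
Comment. Math. Helv. \textbf{93} (2018), 555--586.

\bibitem{EZ26}
A.~Erschler and T.~Zheng,
\emph{Lacunary small groups and their subgroups},
arXiv:2612.05993.

\bibitem{Fli74}
M.~Fliess,
\emph{Matrices de Hankel},
J. Math. Pures Appl. \textbf{53} (1974), 197--222.

\bibitem{Gri85}
R.~I.~Grigorchuk,
\emph{Degrees of growth of finitely generated groups, and the theory of
invariant means},
Math. USSR-Izv. \textbf{25} (1985), 259--300.

\bibitem{Gri91}
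R.~I.~Grigorchuk,
\emph{On growth in group theory},
Proceedings of the International Congress of Mathematicians (Kyoto, 1990),
Math. Soc. Japan, 1991, 325--338.

\bibitem{KV83}
V.~A.~Kaimanovich and A.~M.~Vershik,
\emph{Random walks on discrete groups: boundary and entropy},
Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{KS23}
S.~Kionke and E.~Schesler,
\emph{From telescopes to frames and simple groups},
arXiv:2304.09307.

\bibitem{KoS97}
N.~Korevaar and R.~Schoen,
\emph{Global existence theorems for harmonic maps to non-locally compact
spaces},
Comm. Anal. Geom. \textbf{5} (1997), 333--387.

\bibitem{MB15}
N.~Matte Bon,
\emph{Topological full groups of minimal subshifts with subgroups of
intermediate growth},
J. Mod. Dyn. \textbf{9} (2015), 67--80.

\bibitem{Mok95}
N.~Mok,
\emph{Harmonic forms with values in locally constant Hilbert bundles},
J. Fourier Anal. Appl., Special Issue (1995), 433--453.

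\bibitem{Nek18}
V.~Nekrashevych,
\emph{Palindromic subshifts and simple periodic groups of intermediate growth},
Ann. of Math. \textbf{187} (2018), 667--719.

\bibitem{NekSub}
V.~Nekrashevych,
\emph{Substitutional subshifts and growth of groups},
arXiv:2008.04983.

\bibitem{Oza18}
N.~Ozawa,
\emph{A functional analysis proof of Gromov's polynomial growth theorem},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 549--556.

\bibitem{ST10}
Y.~Shalom and T.~Tao,
\emph{A finitary version of Gromov's polynomial growth theorem},
Geom. Funct. Anal. \textbf{20} (2010), 1502--1547.

\bibitem{Slo18}
W.~Slofstra,
\emph{A group with at least subexponential hyperlinear profile},
arXiv:1806.05267.

\bibitem{VL93}
M.~Vaughan-Lee,
\emph{The restricted Burnside problem},
second edition, Oxford University Press, 1993.

\bibitem{Voi79}
D.~Voiculescu,
\emph{Some results on norm-ideal perturbations of Hilbert space operators},
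J. Operator Theory \textbf{2} (1979), 3--37.

\bibitem{Woe00}
W.~Woess,
\emph{Random walks on infinite graphs and groups},
Cambridge University Press, 2000.

\bibitem{Zel91}
E.~I.~Zelmanov,
\emph{Solution of the restricted Burnside problem for groups of odd exponent},
Math. USSR-Izv. \textbf{36} (1991), 41--60;
\emph{A solution of the restricted Burnside problem for $2$-groups},
Math. USSR-Sb. \textbf{72} (1992), 543--565.

\bibitem{Zha26}
Y.~Zhang,
\emph{Orbital graph structure of alternating full groups and simple torsion
amenable groups of exponential growth},
arXiv:2611.19571.

\end{thebibliography}

\end{document}
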